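# Finite-energy robust safety does not imply a barrier certificate for smooth systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system that stays safe under all disturbances of small amplitude has a barrier certificate. We show that this fails for disturbances of small energy, even when the dynamics are $C^\infty$. For every $p\in(1,\infty)$ we construct a smooth vector field that is safe under all disturbances of small $L^p$ norm and has no barrier certificate. For $p=2$, dimension twelve suffices. The same construction gives a negative answer to Mather's problem, which asks whether the quotient Aubry set of every smooth Tonelli Lagrangian is totally disconnected. This quotient can contain an arc, even for a Riemannian metric on a torus with a suitable cohomology class. The proof uses a recursive Turing machine to confine a neutral variable to a fractal curve at all scales.

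## 1. Introduction

A barrier certificate proves that no solution travels from an initial set to an unsafe set. Its zero level separates the two sets and can be crossed in one direction only [14]. Converse theorems identify the safe systems that admit such a proof, and the answer depends on how much disturbance the system tolerates.

### 1.1. Motivation

The converse theorems of [7, 8, 15] measure a disturbance $w$ by its amplitude. Another standard measure is its energy $\int|w|^2dt$. Energy is what dissipation inequalities bound, and it determines the exponent of the failure probability under weak white noise [4]. One would therefore like to know whether a positive energy margin also yields a certificate.

The obstacle is that a disturbance of tiny amplitude may need so much time to cause a failure that its energy is large. For finitely differentiable dynamics, this happens along Whitney's fractal arcs [17]. Sard's theorem excludes those examples when the dynamics are smooth. Whether smoothness excludes the phenomenon altogether is closely tied to a problem of Mather in Lagrangian dynamics.

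### 1.2. Background

- Ratschan [15] and Liu [7] derive barrier certificates from amplitude margins for differential equations. Maghenem and Ghanbarpour [8] do so for continuous differential inclusions and unbounded safety regions.

- A different weakening of robustness allows only $C^1$-small changes of the model. For diffeomorphisms whose periodic orbits are hyperbolic, Bonatti and Crovisier [1] show that such changes can connect any two points joined by arbitrarily fine pseudo-orbits.

- Mather proved that the quotient Aubry set is totally disconnected in low dimensions [10]. For each finite $r$ he constructed a $C^r$ Lagrangian whose quotient is an interval, in a dimension that grows with $r$ [11]. The $C^\infty$ case is stated as Mather's problem in [3].

- Sorrentino [16] and Fathi, Figalli and Rifford [3] obtained positive answers from Sard-type theorems. These cover smooth Lagrangians whose Aubry set consists of fixed points and periodic orbits, and the Lagrangians $\frac12|\dot x-f(x)|^2$ in dimension at most three. We know of no earlier smooth counterexample.

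### 1.3. Contribution

Theorem 1 shows that, for every finite $p>1$, an $L^p$ margin does not imply a barrier certificate for smooth systems of high enough dimension. Proposition 2 shows that the dimension has to grow with $p$. Theorem 2 answers Mather's problem.

Our system stores a point $\xi$ that only the disturbance can move. It repeatedly magnifies a copy of $\xi$ to test whether $\xi$ lies on a fractal arc, and it shuts down safely if a test fails. A fine test takes a long time, during which $\xi$ could be moved far at little cost. Each test must therefore be interrupted by coarser ones, on a schedule that no cheap disturbance can stop.

The schedule comes from the SMART machine of Cassaigne, Ollinger and Torres-Avilés [2], whose recursion goes back to Hooper [6]. The affine encoding of a Turing machine is Moore's [12], and the arc is of Koch–Whitney type. The new ingredients are a way to nest unboundedly many tests in a single register and the resulting energy bound.

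Section 2 recalls definitions and Section 3 states the results. Section 4 presents the arc and the machine. Sections 5 and 6 prove the theorems, and the Appendix contains two auxiliary arguments.

**Notation.** $\mathbb B$ is the closed unit ball, $e_1,\dots,e_d$ is the standard basis of $\mathbb R^d$, and $\mathbb S^1=\mathbb R/\mathbb Z$. Smooth means $C^\infty$. The positive constants $c$ and $C$ may change from line to line and depend only on the construction.

## 2. Preliminaries

### 2.1. Pseudo-orbits

A *pseudo-orbit* of a map $\Phi$ is a finite sequence $z_0,\dots,z_T$ in its domain. Its *jumps* are the numbers $|z_{t+1}-\Phi(z_t)|$.

### 2.2. The Mather quotient

Let $L$ be a Tonelli Lagrangian on a closed connected manifold $M$. That is, $L$ is superlinear in the velocity and has positive definite Hessian in the velocity. There is a unique constant $c_L$ for which
$$\Pi(x,y):=\liminf_{T\to\infty}\ \inf\Big\{\int_0^T\big(L(\phi,\dot\phi)+c_L\big)\,dt:\ \phi(0)=x,\ \phi(T)=y\Big\}$$
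is finite. The *projected Aubry set* is $\{x:\Pi(x,x)=0\}$. On this set, $\delta_M(x,y):=\Pi(x,y)+\Pi(y,x)$ is a pseudo-metric. The associated metric space is the *Mather quotient*, or quotient Aubry set; see [3].

The *Mañé Lagrangian* of a vector field $f$ on a Riemannian manifold is $\frac12|\dot x-f(x)|^2$. It is Tonelli and has $c_L=0$.

## 3. Problem formulation and results

Let $X_o,X_u\subset\mathbb R^n$ have disjoint closures. Consider
$$\dot x\in F(x)+w(t),\tag{1}$$
where $F$ is continuous with nonempty compact convex values and $w$ is locally integrable. A *failure* is a solution $\phi:[0,T]\to\mathbb R^n$ with $\phi(0)\in X_o$ and $\phi(T)\in X_u$.

**Definition 1.** The system is *robustly safe* if, for some continuous $\epsilon:\mathbb R^n\to(0,\infty)$, no failure has $|w(t)|\le\epsilon(\phi(t))$ almost everywhere. It is *$L^p$-robustly safe* if, for some $E_0>0$, every failure has $\int_0^T|w|^p\,dt\ge E_0$.

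**Definition 2.** A *barrier certificate* is a $C^1$ function $B$ such that $B\le0$ on $X_o$, $B>0$ on $X_u$, and
$$\langle\nabla B(x),\eta\rangle<0\qquad\text{for all }x\in\partial\{B\le0\},\ \eta\in F(x).$$

**Proposition 1** ([8, 9]). *The system is robustly safe if and only if it has a barrier certificate.*

### 3.1. Converse theorems for energy margins

When $p$ exceeds the dimension, a counting argument suffices. It is given in the Appendix.

**Proposition 2.** *Let $F$ be locally Lipschitz and $\mathbb R^n\setminus X_u$ bounded. If the system is $L^p$-robustly safe for some $p>n$, then it has a barrier certificate.*

Our main result is that smoothness cannot replace a restriction on the dimension.

**Theorem 1.** *Let $p\in(1,\infty)$ and $n\ge2\lfloor p\rfloor+8$. There are a smooth compactly supported vector field $f$ on $\mathbb R^n$, a closed ball $X_o$, and a closed set $X_u$ with bounded complement and disjoint from $X_o$, such that $\dot x=f(x)$ is $L^p$-robustly safe and has no barrier certificate.*

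**Corollary 1.** *The system of Theorem 1 has the following properties.*

1. *No $V\in C^n(\mathbb R^n)$ satisfies both $\sup_{X_o}V<\inf_{X_u}V$ and $\langle\nabla V(x),f(x)+w\rangle\le|w|^p$ for all $x,w$.*
2. *Let $p=2$, and let $x_t$ solve $dx_t=f(x_t)\,dt+\nu\,dW_t$ from a point of $X_o$, where $W$ is a Brownian motion. Then, for every $T$,*
$$\limsup_{\nu\to0}\ \nu^2\log\mathbb P\big(x_t\in X_u\text{ for some }t\le T\big)\le-E_0/2.$$

*Proof.* In item 1, since $p>1$, the inequality gives $\langle\nabla V,f\rangle<0$ wherever $\nabla V\ne0$. By Sard's theorem, $V$ has a regular value $r$ between $\sup_{X_o}V$ and $\inf_{X_u}V$. Then $V-r$ would be a barrier certificate.

For item 2, the Freidlin–Wentzell upper bound [4] says that the exponent of a closed set of paths is at most $-\inf\frac12\int_0^T|\dot\phi-f(\phi)|^2dt$, the infimum being over that set. Apply it to the paths that meet $X_u$. ∎

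Thus smooth dissipation inequalities cannot certify any positive fraction of the energy margin of this system.

### 3.2. Application: Mather's problem

**Theorem 2.** *Let $d\ge3$, $n\ge2d+6$ and $\kappa<d/2$.*

1. *Every closed connected Riemannian $n$-manifold carries a smooth vector field whose Mañé Lagrangian has a Mather quotient containing an arc of Hausdorff dimension at least $\kappa$.*
2. *On the $n$-torus, the same conclusion holds for $L=\frac12|\dot x|_g^2-\alpha(\dot x)$, for some smooth Riemannian metric $g$ and smooth closed one-form $\alpha$.*

In particular, Mather's problem has a negative answer in every dimension $n\ge12$.

## 4. Preparatory material

### 4.1. A fractal arc with integer digits

Fix $d\ge2$ and let $\mathcal T=\{\pm e_1,\dots,\pm e_d\}$. For $\tau\in\mathcal T$, define the double cone
$$K_\tau=\{t\tau+y:\ 0\le t\le1,\ y\perp\tau,\ |y|\le\tfrac12\min(t,1-t)\}\subset\mathbb B.$$
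To the edge of $\mathbb Z^d$ from $v$ to $v+\tau$ we attach the cone $v+K_\tau$. A point of this cone other than a tip determines the edge, because its coordinate along $\tau$ is the one farthest from the integers. Hence cones of distinct edges meet only at common vertices. By periodicity, cones of edges with no common vertex are at distance at least some $c_d>0$.

Let $\lambda$ be a large integer and $m=\lfloor\lambda/(10\sqrt d)\rfloor$. Build a self-avoiding lattice path from $0$ to $\lambda e_1$ as follows. Follow the axis to $\lfloor\lambda/2\rfloor e_1$. Sweep the grid $\lfloor\lambda/2\rfloor e_1+\{0,\dots,m-1\}^d$, one slice orthogonal to $e_1$ at a time. Return to the axis in the next slice, and follow the axis to the end.

The cones of all its edges lie in $\lambda K_{e_1}$. This is immediate for edges on the axis. The other cones lie in the ball of radius $\lambda/5$ about $\lambda e_1/2$, which is contained in $\lambda K_{e_1}$. The number $N$ of edges satisfies
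$$N\ge\big(\lambda/(20\sqrt d)\big)^d.\tag{2}$$

By signed permutations of the coordinates, we obtain such a path $v(\tau,0),\dots,v(\tau,N)$ from $0$ to $\lambda\tau$ for every $\tau\in\mathcal T$. Write $\tau[k]=v(\tau,k+1)-v(\tau,k)$. The equations
$$\gamma_\tau(a)=\lambda^{-1}\big(v(\tau,k)+\gamma_{\tau[k]}(Na-k)\big),\qquad k\le Na\le k+1,$$
define, by contraction, continuous curves $\gamma_\tau:[0,1]\to K_\tau$ from $0$ to $\tau$. Put $\gamma=\gamma_{e_1}$ and $\Gamma=\gamma([0,1])$.

A sequence of *digits* $v_1,v_2,\ldots\in\mathbb Z^d$ is *admissible* if, for some $k_i\in\{0,\dots,N-1\}$,
$$\tau_0=e_1,\qquad v_i=v(\tau_{i-1},k_i),\qquad\tau_i=\tau_{i-1}[k_i].$$

**Lemma 1.** *For $\lambda$ large, the following hold.*

1. *If $v_1,\dots,v_j$ is admissible, then $\sum_{i\le j}\lambda^{-i}v_i\in\Gamma$.*
2. *Every $\xi\in\Gamma$ has an admissible sequence with $|\xi-\sum_{i\le j}\lambda^{-i}v_i|\le\lambda^{-j}$ for all $j\ge0$.*
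3. *If $j\ge1$ and $|\gamma(a)-\gamma(a')|\le15\lambda^{-j}$, then $|a-a'|\le2N^{1-j}$.*

*Proof.* Items 1 and 2 follow by iterating the defining equations.

The points $\gamma(kN^{-j})$ form a path in $\lambda^{-j}\mathbb Z^d$, and each intermediate piece of $\gamma$ lies in the rescaled cone of the corresponding edge. This path is self-avoiding by induction on $j$, since distinct cones meet only at tips. If $|a-a'|>2N^{1-j}$, then $\gamma(a)$ and $\gamma(a')$ lie in cones of two edges of generation $j-1$ with no common vertex. Their distance is at least $c_d\lambda^{1-j}$, which exceeds $15\lambda^{-j}$ for large $\lambda$. ∎

### 4.2. A recursive machine

We use the machine of [2] and prove the properties we need. Its tape is indexed by $\mathbb Z$. Each cell is blank or carries one of two marks, $\mathsf O$ or $\mathsf B$. The control state consists of the direction $\sigma=\pm1$ of the last move and a phase, *out* or *back*.

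| Rule | Phase | Current cell | Writes | Moves by | New phase |
|---|---|---|---|---|---|
| 1 | out | blank | $\mathsf O$ | $-\sigma$ | out |
| 2 | out | marked | the same mark | $-\sigma$ | back |
| 3 | back | blank | $\mathsf B$ | $\sigma$ | out |
| 4 | back | $\mathsf O$ | blank | $\sigma$ | out |
| 5 | back | $\mathsf B$ | blank | $-\sigma$ | back |

An *excursion* opens when rule 1 or 3 marks a cell, called its *origin*, and closes when that mark is erased. Its *direction* is that of its first move. Its *size* is the number of consecutive blanks next to the origin in that direction when it opens. The size may be infinite.

**Lemma 2.** *An excursion of finite size $j$ crosses its $j$ blanks in phase out, turns at the next mark, and recrosses them in phase back. Each time it crosses the $i$-th blank, it performs an excursion of size $i-1$ in the opposite direction. It lasts $3^{j+1}$ steps and restores the tape. Afterwards the head leaves the origin with the direction and phase with which it first arrived there. An excursion of infinite size behaves in the same way but never turns.*

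*Proof.* Induct on $j$. At the $i$-th blank, rule 1 or 3 opens an excursion toward the origin, of size $i-1$. By induction, the head then continues with its direction and phase unchanged. Rule 2 turns it at the far mark, and rule 4 or 5 closes the excursion as stated. The number of steps is $3+2\sum_{i=1}^j3^i=3^{j+1}$. The outward part of this argument also covers infinite size. ∎

The next lemma holds for every initial tape. This is what prevents a disturbance from stopping the schedule.

**Lemma 3.** *For all large $j$, from any tape and any control state, the machine opens and closes a rightward excursion of size $j+1$ within $4^j$ steps. Until then it visits fewer than $4j$ cells.*

*Proof.* Put $l=j+3$. We first bound the wait for an excursion of size at least $l$ to open.

During this wait, Lemma 2 lets us treat each excursion as one move across a blank. Its size is the number of consecutive blanks behind the head in phase out, and ahead of the head in phase back. In these terms, the head turns at the first mark it meets in phase out and erases the first mark it meets in phase back.

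Call the stretch up to and including such an erasure a *round*. Within a round, the sizes rise by one at each move in phase out and fall by one at each move in phase back. Each size below $l$ therefore occurs at most twice. So a round lasts fewer than $3^{l+1}$ steps and occupies at most $l+2$ cells.

Round $r$ takes place in a gap between consecutive marks, with $g_r\le\infty$ blanks. The erasure enlarges this gap, so the gaps are nested and $g_{r+1}\ge g_r+1$. Suppose that $g_r>l$.

- If the round ends with rule 5, the next step opens an excursion of size $g_r-1\ge l$.
- If it ends with rule 4, an excursion of size at least $g_r$ opens at the next step, or after one turn.

Thus the wait involves at most $l+2$ rounds and two further steps. All these rounds but the last lie in one interval of $l+2$ cells.

Now let an excursion of size at least $l$ open. Within $3^{l+1}$ steps and $l$ further cells, it performs excursions of sizes $0,\dots,j+2$ in the opposite direction. The last of these contains an excursion of size $j+1$ in the original direction. So size $j+1$ occurs in both directions.

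The total is at most $(l+3)3^{l+1}+2$ steps and $3l+7$ cells, which proves the lemma for large $j$. ∎

## 5. Proof of Theorem 1

### 5.1. Proof steps

Fix integers $d>p$ and $n\ge2d+6$. By (2), we can take $\lambda$ so large that Lemma 1 holds, $\lambda\ge(8d+7)^4$, and
$$N>4(20\lambda)^p.\tag{3}$$
Put
$$\varepsilon_j=(20\lambda)^{-j},\qquad\beta=\frac{p\log(20\lambda)}{\log(N/4)}.$$

**Step 1. The tests.** We give the machine two registers $\xi,Y\in\mathbb R^d$ and a variable $\tau\in\mathcal T\cup\{0\}$. Each mark will carry a saved value of $\tau$. At every step the machine also receives an arbitrary input letter $(\tau',k)\in\mathcal T\times\{0,\dots,N-1\}$.

A step that moves the head by $\sigma^+$ performs
$$\xi^+=\xi,\qquad Y^+=\lambda^{-\sigma^+}(Y+u).$$
Here $u=0$, except in the following four cases.

- (a) Rule 3 with $\sigma=-1$: $u=\xi$.
- (b) Rule 5 with $\sigma=+1$: $u=-\xi$.
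- (c) Rule 1 with $\sigma=-1$ and $\tau\ne0$: $u=-v(\tau,k)$, and $\tau$ is replaced by $\tau[k]$ before the mark is written.
- (d) Rule 5 with $\sigma=-1$, when the mark carries a nonzero value: $u=v(\tau',k)$.

Rules 1 and 3 save $\tau$ in the new mark. They then set $\tau=e_1$ in case (a), and $\tau=0$ otherwise. Rules 4 and 5 restore the saved value.

Two kinds of steps are subject to a *test*:
$$\begin{aligned}|Y+u|&\le2&&\text{when rule 1 or 3 moves the head right,}\\ |Y|&\le2&&\text{when rule 4 or 5 is applied with }\sigma=-1.\end{aligned}\tag{4}$$
So every rightward excursion is tested when it opens and when it closes.

If $h$ is the position of the head, then $Z:=\lambda^hY$ obeys
$$Z^+=Z+\lambda^hu.\tag{5}$$

Call a leftward excursion a *reading* if its mark is $\mathsf B$, and a *probe* if its mark is $\mathsf O$. Apart from the effect of its sub-excursions, a reading with origin $r$ acts on $Z$ as follows:

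1. It adds $\lambda^r\xi$.
2. On the way out, it subtracts $\lambda^{r-i}v_i$ at cell $r-i$, where $v_1,v_2,\dots$ is admissible.
3. On the way back, it adds $\lambda^{r-i}$ times an arbitrary digit at cell $r-i$.
4. It subtracts $\lambda^r\xi$.

A probe has $\tau=0$ and makes no additions of its own.

**Lemma 4.** *Start from the blank tape in phase out, with $\sigma=+1$, $\tau=0$, $Y=0$ and $\xi=\gamma(a)$. There is an input sequence $\omega_a$ along which $|Y|\le2\lambda$ and all tests hold with $3/2$ in place of $2$. For every $m$, there are arbitrarily late times at which the phase, $\sigma$, $\tau$ and $Y$ have their initial values and all cells within distance $m$ of the head are blank.*

**Step 2. A piecewise affine map.** For an alphabet $\{0,\dots,m-1\}$, *pushing* the letter $b$ is the map
$$\ell\mapsto\frac{\ell+2b+1}{2m+1}.$$
It sends $[0,1]$ onto an interval $I_b\subset(0,1)$, and these intervals are separated by gaps of length $1/(2m+1)$. *Popping* $b$ is the inverse map, defined on $I_b$. An infinite word is encoded by the point from which its letters can be popped in order.

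We encode the tape on the two sides of the head by $\ell_-,\ell_+\in[0,1]$. There are $4d+3$ tape symbols, so popping expands by $\mu=8d+7$. We encode the future inputs by $\omega\in[0,1]$ in the same way. Finally, we number the finitely many values of ($\sigma$, phase, $\tau$, current symbol) and represent the $i$-th value by any $s\in[2i,2i+1]$. Let
$$z=(s,\ell_-,\ell_+,\omega,Y,\xi)\in\mathbb R^{2d+4}.$$

Each choice of $i$, of the tape symbol to be popped and of the input letter determines a step, and a compact convex set on which we define it. This set is given by:

- the interval conditions on $s,\ell_-,\ell_+,\omega$;
- the bounds $|Y|\le3\lambda$ and $|\xi|\le2$;
- the test (4), if the step has one.

These sets are pairwise disjoint. Let $A$ be their union.

On each set, the map $\Phi$ pushes the written symbol onto $\ell_{-\sigma^+}$, pops $\ell_{\sigma^+}$ and $\omega$, and updates $(Y,\xi)$. It sends $s$, by an increasing affine map, into the middle third of the next interval. We use disjoint subintervals for different sets. Then $\Phi:A\to\mathbb R^{2d+4}$ is injective, and it is affine with positive determinant on each set.

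If $n>2d+6$, we append $n-2d-6$ coordinates in $[-1,1]$, which $\Phi$ halves and which are zero in encoded states. Thus $z\in\mathbb R^{n-2}$.

**Lemma 5.** *There is $j_0$ such that the following holds for $j\ge j_0$. If $z_0,\dots,z_{4^j}\in A$ is a pseudo-orbit with all jumps at most $\varepsilon_j$, then every $\xi_t$ is within $7\lambda^{-j}$ of $\Gamma$.*

**Step 3. The energy bound.** We apply Lemma 5 at each time, at the finest scale that the nearby jumps permit.

**Lemma 6.** *If a pseudo-orbit in $A$ has $\xi_0=\gamma(a)$ and $\xi_T=\gamma(a')$, then the sum of the $p$-th powers of its jumps is at least $c|a-a'|^\beta$.*

**Step 4. The flow.** We make departure from $A$ irreversible and pass to continuous time.

**Lemma 7.** *On $\mathbb S^1\times\mathbb R^{n-1}$, with coordinates $(\theta,\zeta)$, there are a smooth vector field $f_0=(1,X(\theta,\zeta))$ with $X$ compactly supported, a compact set $Q$, and points $P_a\in Q$ for $a\in[0,1]$, such that the solutions of $\dot x=f_0(x)+w$ have the following properties.*

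1. *For all $a,a'$ and $\delta>0$, there are solutions in $Q$ from $P_a$ to $P_{a'}$, of arbitrarily long duration, for which $w$ vanishes outside three unit intervals and $|w|\le C(|\gamma(a)-\gamma(a')|+\delta)$.*
2. *A solution from $P_a$ that leaves $Q$ has $\int|w|^p\ge c$. A solution from $P_a$ to $P_{a'}$ has $\int|w|^p\ge c|a-a'|^\beta$.*

We can now prove Theorem 1. Take $d=\lfloor p\rfloor+1$. Choose a ball whose product with $\mathbb S^1$ contains a neighborhood of $Q$, and embed this product in $\mathbb R^n$ by polar coordinates. Transport $f_0$, and multiply it by a cutoff equal to one near $Q$. Call the result $f$.

The embedding changes the norms of disturbances by bounded factors. By item 2, a solution from $P_a$ with small energy cannot reach the region where the cutoff acts. Hence Lemma 7 holds for $f$.

For small $r>0$, set
$$X_o=P_0+r\mathbb B,\qquad X_u=(P_1+r\mathbb B)\cup\{x:\operatorname{dist}(x,Q)\ge1\}.$$
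Since $f$ is bounded, a failure with $\int|w|^p\le1$ has duration bounded below, uniformly for small $r$. Add a linear ramp of height at most $r$ at its start, so that it begins at $P_0$. If it ends in $P_1+r\mathbb B$, add another so that it ends at $P_1$. This changes $\|w\|_{L^p}$ by at most $Cr$. The new solution reaches $P_1$ or leaves $Q$, so item 2 gives $L^p$-robust safety for small $r$.

On the other hand, subdivide $[0,1]$ finely and concatenate the solutions of item 1. This gives failures that stay in $Q$ and have arbitrarily small $\sup|w|$. Every continuous positive margin is bounded below on $Q$, so the system is not robustly safe. By Proposition 1, it has no barrier certificate. ∎

### 5.2. Proof of Lemma 4

Take digits $v_1,v_2,\dots$ for $\gamma(a)$ from Lemma 1(2). Choose the inputs so that every reading subtracts $v_i$ at its $i$-th blank on the way out and adds $v_i$ there on the way back.

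By (5), a closed reading contributes nothing to $Z$. An open reading with origin $r$, with $i$ digits currently subtracted, contributes a vector of norm at most $\lambda^{r-i}$.

If such a reading has an open sub-excursion, then $r-i$ is the origin of that rightward excursion. The origins of nested rightward excursions are distinct and at most $h$. At most one open reading has no open sub-excursion, and for it $r-i\le h+1$. Therefore
$$|Y|\le\lambda+1+\lambda^{-1}+\cdots\le2\lambda.$$
The quantities in (4) are evaluated just after a rightward excursion opens or just before it closes. At those moments every open reading has an open sub-excursion, so the bound is $1+\lambda^{-1}+\cdots\le3/2$.

The first step opens a probe of infinite size, which performs rightward excursions of all sizes. Consider the arrival at the middle cell of a large one, during its phase out. No reading is open, so $Y=0$. Also $\sigma=+1$ and $\tau=0$, and the only marks are at the two ends of this excursion. These are the required times. ∎

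### 5.3. Proof of Lemma 5

*The pseudo-orbit follows a run of the machine.* The convex sets visited by the pseudo-orbit determine a sequence of steps. The control states of consecutive steps match, since the jumps are smaller than one.

As long as at most $4j$ cells have been visited, a pop that corresponds to an earlier push returns the pushed symbol. Indeed, by induction, the intervening operations on that coordinate cancel in pairs. They amplify each jump by at most $\mu^{4j}$. The accumulated error is at most
$$4^j\mu^{4j}\varepsilon_j\le5^{-j},$$
which is smaller than the gap $1/\mu$ for large $j$.

The remaining pops define an initial tape, so the steps form a run of the machine. By Lemma 3, they include a complete rightward excursion of size $j+1$. Let $q$ be its origin and $r=q+j+1$ its last blank.

*Removing the jumps.* Let $\bar\xi$ be the value of $\xi$ when this excursion opens. Let $\bar Z$ agree with $Z$ at that time and then follow (5) exactly, with the same steps and with $\bar\xi$ in place of $\xi$. During the excursion, $h\le r+1$ and $|\xi_t-\bar\xi|\le4^j\varepsilon_j$. Hence, for large $j$,
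$$|Z-\bar Z|\le2\cdot16^j\varepsilon_j\lambda^{r+1}\le\lambda^{q+1}.\tag{6}$$
The same bound holds just after an addition, before the next jump.

*Inner rightward excursions do not change $\bar Z$.* Consider one of them, with origin $q'\ge q+1$. Compare $\bar Z$ just after its opening step and just before its closing step. In between, the additions of $\pm\bar\xi$ cancel in pairs, and digits are added only at cells to the right of $q'$. So the difference belongs to $\lambda^{q'+1}\mathbb Z^d$. By (4) and (6), its norm is at most $6\lambda^{q'}$. Since $\lambda>6$, it is zero.

*The test of $\bar\xi$.* At cell $r$, the machine performs a probe of size $j$. It then turns at $r+1$ and immediately performs a reading of size $j$ from $r$.

By the preceding paragraph, $\bar Z$ has a single value $Z_*$ throughout the probe, outside its sub-excursions. The test made by the probe at cell $q+1$, together with (6), gives
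$$|Z_*|\le3\lambda^{q+1}.$$
The reading starts from the same value $Z_*$. On its way out, its test at cell $q+1$ gives
$$\Big|Z_*+\lambda^r\Big(\bar\xi-\sum_{i=1}^j\lambda^{-i}v_i\Big)\Big|\le3\lambda^{q+1}$$
for an admissible sequence $v_1,\dots,v_j$. By Lemma 1(1), $\operatorname{dist}(\bar\xi,\Gamma)\le6\lambda^{-j}$. Finally, every $\xi_t$ is within $4^j\varepsilon_j\le\lambda^{-j}$ of $\bar\xi$. ∎

### 5.4. Proof of Lemma 6

Let $E$ be the sum of the $p$-th powers of the jumps. Since $(4/N)^i=\varepsilon_i^{p/\beta}$, it suffices to prove, for $i\ge j_0$, that
$$E\le\varepsilon_i^p\quad\Longrightarrow\quad|a-a'|\le C(4/N)^i.\tag{7}$$

Assume $E\le\varepsilon_i^p$, so that every jump is at most $\varepsilon_i$. If $T<4^i$, then $|\xi_T-\xi_0|\le\lambda^{-i}$, and Lemma 1(3) gives (7).

Otherwise, let $J\ge i$ satisfy $4^J\le T<4^{J+1}$. Choose $a_t$ so that $\gamma(a_t)$ is a point of $\Gamma$ nearest to $\xi_t$, with $a_0=a$ and $a_T=a'$. For $t<T$, let $j(t)$ be the largest $j\in[i,J]$ such that all jumps within time $4^j$ of $t$ are at most $\varepsilon_j$.

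Apply Lemma 5 to a segment of $4^{j(t)}$ steps that contains $t$ and $t+1$. It gives $|\gamma(a_{t+1})-\gamma(a_t)|\le15\lambda^{-j(t)}$. By Lemma 1(3),
$$|a_{t+1}-a_t|\le2N^{1-j(t)}.$$

If $j(t)=j<J$, then some jump within time $4^{j+1}$ of $t$ exceeds $\varepsilon_{j+1}$. There are at most $E\varepsilon_{j+1}^{-p}$ such jumps, and hence at most $3\cdot4^{j+1}E\varepsilon_{j+1}^{-p}$ such times $t$. Summing over $t$ yields
$$|a-a'|\le C\Big(\frac4N\Big)^J+CE\sum_{j\ge i}\Big(\frac{4(20\lambda)^p}{N}\Big)^j.$$
The series converges by (3). Since $E\le(20\lambda)^{-pi}$, we obtain (7). ∎

### 5.5. Proof of Lemma 7

*Construction.* By Lemma 8 in the Appendix, $\Phi$ extends to a smooth diffeomorphism of $\mathbb R^{n-2}$ that is isotopic to the identity. We may assume that $A$ and the support of the isotopy lie in $R\mathbb B$, with $R\ge1$. Compose the extension with a radial diffeomorphism that fixes $R\mathbb B$ and sends $3R\mathbb B$ into $2R\mathbb B$. We still call the result $\Phi$.

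Encode the states of the runs in Lemma 4, with any $s$ in the relevant middle third and any input letters after the current one. These points satisfy all inequalities defining $A$ with a uniform margin. So there is a smooth $\psi:\mathbb R^{n-2}\to[0,1]$ that vanishes at all of them and equals one outside $A$.

Choose a smooth increasing diffeomorphism $H$ of $\mathbb R$ with $H(y)=y/2$ on $[-1,1]$ and $H([2,12])\subset[4,6]$. For $\zeta=(z,y)$, put
$$G(z,y)=\big(\Phi(z),\,H(y)+4\psi(z)\big),\qquad D=3R\mathbb B\times[-1,12].$$
A pseudo-orbit of $G$ that starts in $D$ and has jumps at most $1/2$ stays in $D$. Moreover,
$$z_t\notin A\quad\Longrightarrow\quad y_{t'}\ge3\ \text{ for all }t'>t.\tag{8}$$

The diffeomorphism $G$ is isotopic to the identity. Make the isotopy stationary near its endpoints, and cut off its generating vector field away from the track of $D$. This gives a smooth, compactly supported field $X(\theta,\zeta)$, periodic in $\theta$, whose period map equals $G$ on $D$.

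Let $z_a$ encode the initial state of Lemma 4, with input $\omega_a$. For its $s$-coordinate, take a limit of the values of $s$ along return times of that lemma with $m\to\infty$. This limit does not depend on the initial value of $s$, because $\Phi$ contracts $s$ within each interval. Put $P_a=(0,z_a,0)$.

*Item 1.* Choose late return times $t_1$ for $a$ and $t_2$ for $a'$, from the sequences just used. Consider the input made of the first $t_1$ letters of $\omega_a$, then the first $t_2$ letters of $\omega_{a'}$, and then all of $\omega_{a'}$. Starting from $z_a$, make three jumps.

1. At the first step, switch to this input.
2. At time $t_1$, blank the tape and replace $\gamma(a)$ by $\gamma(a')$.
3. At time $t_1+t_2$, jump to $z_{a'}$.

For late enough return times, the first and third jumps are at most $\delta$. The second is at most $|\gamma(a)-\gamma(a')|+\delta$. Throughout, $\psi=0$ and $y=0$.

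A jump by a vector $e$ is realized by adding $te$, for $0\le t\le1$, to the undisturbed solution during the preceding period. Since $X$ is Lipschitz, this requires $|w|\le C|e|$. All these solutions lie in a fixed compact set, which we include in $Q$.

*Item 2.* Consider a solution from $P_a$. We may assume that $\int|w|^p$ is as small as we wish. Then $\int|w|$ is small on every interval of length two.

Lift $\theta$ to $\mathbb R$, and take times $0=t_0<t_1<\cdots$ with $\theta(t_k)=k$. Since $\dot\theta$ differs from one by at most $|w|$, we have $t_{k+1}-t_k\le2$ and
$$|t_{k+1}-t_k-1|\le\int_{t_k}^{t_{k+1}}|w|.$$
If $\zeta(t_k)\in D$, then Grönwall's and Hölder's inequalities give
$$|\zeta(t_{k+1})-G(\zeta(t_k))|^p\le C\int_{t_k}^{t_{k+1}}|w|^p.\tag{9}$$
These jumps are at most $1/2$, so all $\zeta(t_k)$ lie in $D$. As $X$ is bounded, the solution stays in a fixed compact set, which we also include in $Q$.

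Suppose that the solution ends at $P_{a'}$. By item 1, we may prefix it with a long loop at $P_a$ of arbitrarily small energy. We may therefore take its final time to be some $t_k$ with $k\ge1$. Its final value of $y$ is zero, so (8) shows that all sampled values of $z$ lie in $A$. Lemma 6 and (9) give $\int|w|^p\ge c|a-a'|^\beta$. ∎

## 6. Proof of Theorem 2

Apply Lemma 7 with $p=2$ and the given $d$. By (2), we may choose $\lambda$ so large that $1/\beta\ge\kappa$.

For item 1, embed a neighborhood of $Q$ in a chart of $M$, cut off $f_0$ as in Section 5.1, and extend by zero. As before, the estimates of Lemma 7 persist with different constants. For the Mañé Lagrangian they give
$$c|a-a'|^\beta\le\Pi(P_a,P_{a'})\le C|\gamma(a)-\gamma(a')|^2.\tag{10}$$

Taking $a=a'$ shows that every $P_a$ lies in the projected Aubry set. By (10), the map sending $a$ to the class of $P_a$ is continuous and injective, so its image is an arc. Its inverse maps this arc onto $[0,1]$ and satisfies
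$$|a-a'|\le C\,\delta_M(P_a,P_{a'})^{1/\beta}.$$
Hence the arc has Hausdorff dimension at least $1/\beta$.

For item 2, identify the opposite faces of a large cube in $\mathbb R^{n-1}$. Then $f_0=(1,X)$ is a smooth vector field on the $n$-torus, and (10) holds for its Mañé Lagrangian in any Riemannian metric. Choose
$$g=d\theta^2+|d\zeta-X\,d\theta|^2.$$
Then
$$\tfrac12|\dot x-f_0|_g^2=\tfrac12(\dot\theta-1)^2+\tfrac12|\dot\zeta-X\dot\theta|^2=\tfrac12|\dot x|_g^2-d\theta(\dot x)+\tfrac12.$$
An additive constant does not change the Mather quotient, so we can take $\alpha=d\theta$. ∎

## 7. Conclusion

An amplitude margin always yields a barrier certificate. An energy margin need not, even for smooth dynamics and a bounded safety region. The same construction shows that the Mather quotient of a smooth Lagrangian can contain an arc.

The construction uses maps that are exactly affine on open sets, so it does not settle the real-analytic or polynomial case. We also do not determine the smallest dimension in which a smooth example exists.

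## Appendix

**Proof of Proposition 2.** Suppose that the system is not robustly safe. Then, for every $\delta\in(0,1)$, there is a failure $\phi:[0,T]\to\mathbb R^n$ with $|w|\le\delta$. By stopping it early, we may assume that it stays in a fixed ball. Partition this ball into $O(\delta^{-n})$ sets of diameter at most $\delta$.

Put $i_0=0$. While $i_r<\lfloor T\rfloor$, let $i_{r+1}$ be the last integer time at which $\phi$ lies in the same set as $\phi(i_r+1)$. The points $\phi(i_r)$ with $r\ge1$ lie in distinct sets, so there are $O(\delta^{-n})$ of them. Concatenate the curves
$$t\mapsto\phi(i_r+t)+t\big(\phi(i_{r+1})-\phi(i_r+1)\big),\qquad0\le t\le1,$$
and append $\phi|_{[\lfloor T\rfloor,T]}$.

Since $F$ is locally Lipschitz, the result is a failure with disturbance $O(\delta)$ and duration $O(\delta^{-n})$. Thus $\int|w|^p=O(\delta^{p-n})$, which tends to zero. This contradicts $L^p$-robust safety. So the system is robustly safe, and Proposition 1 applies. ∎

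**Lemma 8.** *Let $A_1,\dots,A_k\subset\mathbb R^m$, with $m\ge2$, be disjoint compact convex sets. Let $\Phi_i$ be affine maps with positive determinant such that the sets $\Phi_i(A_i)$ are disjoint. Then some compactly supported smooth isotopy leads from the identity to a diffeomorphism equal to $\Phi_i$ on each $A_i$.*

*Proof.* Choose points $b_i\in A_i$. Since $m\ge2$, they can be moved smoothly to the points $\Phi_i(b_i)$ without collisions. Also join the identity to the linear part of each $\Phi_i$ through invertible matrices.

Shrink each $A_i$ toward $b_i$ by a homothety. Carry the shrunken sets along the chosen paths of points and matrices; they remain disjoint if they are small enough. Finally, expand them onto the sets $\Phi_i(A_i)$. By convexity, the sets are also disjoint during the first and last stages.

The velocity of this motion is an affine field on each moving set. Extend these fields with smooth cutoffs and integrate, as in the isotopy extension theorem [5, 13]. ∎
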